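\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\la}{\left\langle}
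\newcommand{\ra}{\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On the isotropy of XY and Heisenberg spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Sherrington--Kirkpatrick model with spins on a sphere in $\R^D$, in an isotropic Gaussian field that may be zero. The cases $D=2$ and $D=3$ are the XY and Heisenberg spin glasses. Their replica solution presumes that the self-overlap matrix does not break the rotational symmetry. We prove this for every $D$ and every positive temperature, with no constraint or correction on the self-overlap. The limit free energy, previously known as a sup-inf over matrices and matrix-valued paths, is the minimum of a strictly convex functional of one probability measure on the unit interval. We deduce that the de Almeida--Thouless line predicted by Sharma and Young is the exact phase boundary, and we obtain a scalar formula for the ground state energy.

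The lower bound uses a symmetric external field driven by a Ruelle probability cascade, as in the work~\cite{chenPotts} on the corrected Potts model. For the upper bound, we let the coordinates enter the Parisi PDE at different times and show that the resulting bound is largest when these times coincide.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the mean-field spin glass with $O(D)$-symmetric spins, which is defined in Section~\ref{s.setting}. In Section~\ref{s.iso}, we discuss whether its self-overlap can break the symmetry. Our first main result, Theorem~\ref{t.iso}, says that it never does. In Section~\ref{s.formula}, we state the second one, Theorem~\ref{t.formula}, which gives a Parisi formula with a scalar order parameter and a unique minimizer. In Section~\ref{s.phase}, we use this formula to locate the replica symmetric phase (Theorem~\ref{t.AT}) and to compute the ground state energy (Theorem~\ref{t.GS}).

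\subsection{Setting}\label{s.setting}
Let $D\geq2$ be an integer and let $P_1$ be the uniform probability measure on the sphere $\{\tau\in\R^D:|\tau|^2=D\}$. A configuration is a $D\times N$ matrix $\sigma$ whose columns $\sigma_1,\dots,\sigma_N$ lie on this sphere, and $P_N=P_1^{\otimes N}$. The notation $a\cdot b$ stands for the Euclidean or Frobenius inner product, and $|a|$ for the associated norm. We write $\Id$ for the $D\times D$ identity matrix and $\eta$ for a standard Gaussian vector. The words ``increasing'' and ``decreasing'' are used in the weak sense.

Given $h\geq0$, the Hamiltonian is
\begin{align*}
H_N(\sigma)=\frac1{\sqrt{2N}}\sum_{i,j=1}^N g_{ij}\,\sigma_i\cdot\sigma_j+h\sum_{i=1}^N g_i\cdot\sigma_i,
\end{align*}
where $g_{ij}\in\R$ and $g_i\in\R^D$ are independent and standard Gaussian. Its covariance is
\begin{align*}
\E H_N(\sigma)H_N(\sigma')=N\xi\Big(\frac{\sigma\sigma'^\intercal}{N}\Big),\qquad \xi(a)=\frac12|a|^2+h^2\tr a .
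\end{align*}
For $\beta>0$, we let $\la\cdot\ra_N$ be the Gibbs measure proportional to $e^{\beta H_N}\d P_N$, and we set
\begin{align*}
F_N=\frac1N\E\log\int\exp(\beta H_N(\sigma))\,\d P_N(\sigma).
\end{align*}

\subsection{Isotropy of the self-overlap}\label{s.iso}
The \emph{self-overlap} $\sigma\sigma^\intercal/N$ belongs to the set $\cS$ of positive semi-definite matrices with trace $D$. Panchenko~\cite{panVec} showed (for $h=0$) that $F_N$ converges to a supremum over $Q\in\cS$ of an infimum over Lagrange multipliers and increasing matrix-valued paths from $0$ to $Q$. The physics solution, which starts with~\cite{AJKT}, instead takes $Q=\Id$ and a scalar order parameter. In physical terms, it assumes that there is no \emph{quadrupolar order}: the spins select no preferred axis or plane.

Symmetry does not justify this assumption. It only shows that the contribution of $Q$ depends on the spectrum of $Q$. Moreover,
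\begin{align}\label{e.xiQ}
\xi(Q)=\xi(\Id)+\tfrac12|Q-\Id|^2,\qquad\forall Q\in\cS,
\end{align}
so anisotropic configurations have a larger variance and could dominate at low temperature. This is what happens in the Potts spin glass with many colors~\cite{mourratColor}. We show that it does not happen for spins on a sphere.

\begin{theorem}\label{t.iso}
For every $D\geq2$, $\beta>0$, $h\geq0$, and $\eps>0$, there is $C<\infty$ such that
\begin{align*}
\E\la\one_{\{|\sigma\sigma^\intercal/N-\Id|\geq\eps\}}\ra_N\leq Ce^{-N/C},\qquad\forall N\in\N.
\end{align*}
\end{theorem}

\subsection{Scalar Parisi formula and uniqueness of the minimizer}\label{s.formula}
Set
\begin{align*}
\phi(x)=\log\int e^{\beta x\cdot\tau}\d P_1(\tau),\qquad x\in\R^D.
\end{align*}
This function is radial and strictly convex, and it satisfies
\begin{align}\label{e.phi}
\Delta\phi+|\nabla\phi|^2=D\beta^2 .
\end{align}
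Let $\cM$ be the set of cumulative distribution functions of probability measures on $[0,1]$. For $\alpha\in\cM$, let $\Phi_\alpha:[0,1]\times\R^D\to\R$ solve
\begin{align}\label{e.PDE}
\partial_s\Phi_\alpha+\tfrac12\big(\Delta\Phi_\alpha+\alpha(s)|\nabla\Phi_\alpha|^2\big)=0,\qquad\Phi_\alpha(1,\cdot)=\phi,
\end{align}
in the sense explained in Section~\ref{s.stag}. The solution is radial, so this is in effect an equation in one space variable. Define
\begin{align*}
\sF(\alpha)=\E\Phi_\alpha(0,h\eta)-\frac{D\beta^2}2\int_0^1 s\,\alpha(s)\,\d s .
\end{align*}

\begin{theorem}\label{t.formula}
For every $D\geq2$, $\beta>0$, and $h\geq0$,
\begin{align*}
\lim_{N\to\infty}F_N=\min_{\alpha\in\cM}\sF(\alpha).
\end{align*}
The functional $\sF$ is strictly convex, and so the minimizer is unique.
\end{theorem}

\subsection{Parisi measures and ground states}\label{s.phase}
We call the measure represented by the minimizer the \emph{Parisi measure}. The model is \emph{replica symmetric} if this is a Dirac mass. From a local stability analysis, Sharma and Young~\cite{SY} predicted that the replica symmetric phase is bounded by a de Almeida--Thouless line. The next result shows that the local criterion is exact.

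\begin{theorem}\label{t.AT}
Let $q\in[0,1]$. The Parisi measure is $\delta_q$ if and only if
\begin{align}\label{e.AT}
\E\big|\nabla\phi\big(\sqrt{q+h^2}\,\eta\big)\big|^2=D\beta^2q
\qquad\text{and}\qquad
\E\big|\nabla^2\phi\big(\sqrt{q+h^2}\,\eta\big)\big|^2\leq D\beta^2 .
\end{align}
If $h=0$ and $\beta\leq1$, then the Parisi measure is $\delta_0$ and $\lim_N F_N=D\beta^2/4$. If $h=0$ and $\beta>1$, then it is not a Dirac mass and $\lim_N F_N<D\beta^2/4$.
\end{theorem}

For an increasing step function $\gamma:[0,1)\to[0,\infty)$, let $\Psi_\gamma$ be the Cole--Hopf solution of~\eqref{e.PDE} with $\gamma$ in place of $\alpha$ and $\sqrt D|x|$ in place of $\phi(x)$. Step functions always have finitely many steps. Set
\begin{align*}
\sE(\gamma)=\E\Psi_\gamma(0,h\eta)-\frac D2\int_0^1s\,\gamma(s)\,\d s.
\end{align*}

\begin{theorem}\label{t.GS}
For every $D\geq 2$ and $h\geq 0$, we have $\lim_{N\to\infty}\frac1N\E\max_\sigma H_N(\sigma)=\inf_\gamma\sE(\gamma)$.
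\end{theorem}

For $h=0$, this computes the rank-$D$ Grothendieck problem of the GOE matrix $W=((g_{ij}+g_{ji})/\sqrt{2N})_{i,j}$. The expected maximum of $N^{-1}W\cdot M$, over positive semi-definite $M$ with unit diagonal and rank at most $D$, tends to $\frac2D\inf\sE$.

Our results have some limitations. The proof needs the full $O(D)$ symmetry, so it does not cover the uniform field of Gabay and Toulouse~\cite{GT}. It also uses that the interaction is quadratic. Lastly, we treat the Parisi measure only as a minimizer and do not identify the limit law of the overlap between two replicas.

\subsection{Related works}
The Parisi formula for Ising spins is due to Guerra~\cite{guerra} and Talagrand~\cite{tal}. For vector spins, bounds were obtained in~\cite{BK} and the limit in~\cite{panVec}, where the XY and Heisenberg models are listed as examples. General convex interactions are treated in~\cite{CM}, and non-convex ones recently in~\cite{CHI}. Zero-temperature formulas appear in~\cite{AC17} for Ising spins and, with matrix-valued parameters, in~\cite{dom} for vector spins.

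Bates and Sohn~\cite{BS} first used symmetry to reduce a matrix-valued order parameter to a scalar one. They did so for the Potts model constrained to balanced configurations. H.-B.~Chen~\cite{chenPotts} obtained such a reduction for the Potts model with self-overlap correction, and Issa~\cite{issa} extended it to other permutation-invariant models. Manai and Warzel~\cite{MW} simplified the formula for the quantum model, again with a correction or a constraint. Removing the constraint or correction is a separate problem. For the Potts model, the symmetric formula suggested in~\cite{BS} fails for large numbers of colors~\cite{mourratColor,kim}, although it holds at high temperature~\cite{kim}. To our knowledge, the corresponding question for spins on a sphere was open for every $D\geq2$.

Our lower bound follows the idea of~\cite{chenPotts}. We add a symmetric cascade field, which comes from Mourrat's Hamilton--Jacobi approach~\cite{mourratHJ}. The results of~\cite{CM} then give an optimal path that is a limit of conditional expectations of the overlap, and this path inherits the symmetry.

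The new part is the matching upper bound. For a self-overlap with eigenvalues $\lambda_i$, we use Guerra's interpolation along a path in which all coordinates move at the same speed, but the $i$-th one starts at time $1-h^2-\lambda_i$. The solution of the Parisi PDE is then radial in the coordinates that have started, and it is a concave function of $|x|^2$ there. Together with the stability of the optimal $\alpha$, this concavity shows that the bound increases when the two earliest starting times move toward each other.

The optimality conditions in Lemma~\ref{l.opt} adapt those known for Ising spins~\cite{ACprop,JT}. The proof of strict convexity is the argument of Auffinger and W.-K.~Chen~\cite{AC15}, which was extended to vector spins in~\cite{chenPDE}. The Ising analogue of Theorem~\ref{t.AT} is due to W.-K.~Chen~\cite{wkchen}, and our proof follows the same plan.

\section{Enriched free energy}\label{s.enriched}

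Let $\fR$ be the Ruelle probability cascade whose overlap $\omega\wedge\omega'$ is uniform on $[0,1]$ under $\E\fR^{\otimes2}$; see~\cite[Chapter~2]{pan} and~\cite[Section~4]{CM}. A \emph{path} is a bounded increasing map $q$ from $[0,1)$ to the positive semi-definite $D\times D$ matrices, and $q(1)$ denotes its limit at $1$. Given $\fR$, let $z^q(\omega)$ be the centered $\R^D$-valued Gaussian process with covariance $q(\omega\wedge\omega')$. Let $Z^q_N(\omega)$ be the matrix whose $N$ columns are independent copies of it, independent of $H_N$. Set
\begin{gather*}
H^q_N(\sigma,\omega)=\beta H_N(\sigma)-\frac{N\beta^2}2\xi\Big(\frac{\sigma\sigma^\intercal}N\Big)+\beta Z^q_N(\omega)\cdot\sigma-\frac{\beta^2}2q(1)\cdot\sigma\sigma^\intercal,\\
f_N(q)=\frac1N\E\log\iint e^{H_N^q(\sigma,\omega)}\d P_N(\sigma)\d\fR(\omega),\\
\psi(q)=\E\log\iint e^{\beta z^q(\omega)\cdot\tau-\frac{\beta^2}2q(1)\cdot\tau\tau^\intercal}\d P_1(\tau)\d\fR(\omega).
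\end{gather*}
We write $\la\cdot\ra_{N,q}$ for the Gibbs measure of $H^q_N$, and $(\sigma,\omega)$, $(\sigma',\omega')$ for two replicas.

The next statement is a special case of~\cite[Propositions~5.1 and~8.1, Corollary~8.7]{CM}, in the form recorded in~\cite[Section~2]{chenPotts}. It applies because $\xi$ is convex. Our $f_N(q)$ is $-\overline F_N(\beta^2/2,\beta^2q/2)$ in the notation of~\cite{CM}, and we have used $\nabla\xi(a)=a+h^2\Id$ and $a\cdot\nabla\xi(a)-\xi(a)=|a|^2/2$.

\begin{proposition}[\cite{CM}]\label{p.CM}
The limit $f(q)=\lim_N f_N(q)$ exists for every path $q$. Both $f$ and $\psi$ are Lipschitz for the $L^1$ distance. If $q(u)=\eps u\,\Id$ with $\eps>0$, then there is a path $p$ such that
\begin{align*}
f(q)=\psi(q+p+h^2\Id)+\frac{\beta^2}4\int_0^1|p(u)|^2\d u .
\end{align*}
Moreover, $p$ is the $L^1$ limit of functions $p_N$ such that $p_N(\omega\wedge\omega')$ is the conditional expectation of $\sigma\sigma'^\intercal/N$ given $\omega\wedge\omega'$ under $\E\la\cdot\ra_{N,q}$.
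\end{proposition}

We also use the \emph{invariance} of the cascade (\cite[Theorem~4.4]{pan} and~\cite[Proposition~4.8]{CM}), in two forms. First, $\omega\wedge\omega'$ is uniform under $\E\la\cdot\ra_{N,q}$. Second, let $q$ be a step path and let $\nu$ be a finite nonzero measure on configurations. Then $q(\omega\wedge\omega')$ has the same averaged law under the Gibbs measure proportional to $e^{Z^q_N(\omega)\cdot\sigma}\d\nu(\sigma)\d\fR(\omega)$ as under $\fR$.

For increasing $\zeta:[0,1)\to[0,1]$, define
\begin{align*}
\sP(\zeta)=\psi\big((\zeta+h^2)\Id\big)+\frac{D\beta^2}4\int_0^1\zeta(u)^2\d u+\frac{\beta^2}2\xi(\Id).
\end{align*}

\begin{proposition}\label{p.lower}
We have $\liminf_{N\to\infty}F_N\geq\inf_\zeta\sP(\zeta)$.
\end{proposition}

\begin{proof}
Take $q(u)=\eps u\,\Id$ and let $p$, $p_N$ be as in Proposition~\ref{p.CM}. For $O\in O(D)$, we have $\xi(OaO^\intercal)=\xi(a)$ and $q(u)\cdot OaO^\intercal=q(u)\cdot a$. Hence, given $\fR$, the processes $H^q_N(O\sigma,\omega)$ and $H^q_N(\sigma,\omega)$ have the same law. Since $P_N$ is invariant under $\sigma\mapsto O\sigma$, the triples $(O\sigma,O\sigma',\omega\wedge\omega')$ and $(\sigma,\sigma',\omega\wedge\omega')$ have the same law under $\E\la\cdot\ra_{N,q}$. It follows that $Op_NO^\intercal=p_N$, and then $OpO^\intercal=p$, almost everywhere.

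Letting $O$ range over a countable dense set, we get $p=\zeta\Id$ for a scalar function $\zeta$. This function is nonnegative and increasing because $p$ is a path. It is at most $1$ because $\tr(\sigma\sigma'^\intercal)\leq DN$. The Lipschitz bounds now give
\begin{align*}
f(0)+\frac{\beta^2}2\xi(\Id)\geq\sP(\zeta)-C\eps
\end{align*}
with $C$ independent of $\eps$. By~\eqref{e.xiQ}, we have $F_N\geq f_N(0)+\frac{\beta^2}2\xi(\Id)$. We conclude by letting $N\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Staggered Parisi functionals}\label{s.stag}

Set $s_0=-D-h^2$ and let $\cM_*$ be the set of cumulative distribution functions of probability measures on $[s_0,1]$. It is compact in $L^1$, and we view $\cM$ as a subset of it. We write $\mu=\d\alpha$ for the measure represented by $\alpha$, and $\alpha^{-1}$ for its quantile function. The starting times range over
\begin{align*}
\cT=\Big\{t\in\R^D:\ \sum_{i}t_i=-Dh^2,\ \max_it_i\leq1-h^2\Big\}\subset(s_0,1]^D .
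\end{align*}
For $Q\in\cS$ with eigenvalues $\lambda_1\geq\dots\geq\lambda_D$, we set $t(Q)=(1-h^2-\lambda_i)_{i\leq D}\in\cT$. We write $t^\circ=t(\Id)=(-h^2,\dots,-h^2)$. For $t\in\cT$, let
\begin{align*}
e_i(s)=\one_{\{s\geq t_i\}},\qquad\Lambda(s)=\diag\big((s-t_i)_+\big)_{i\leq D}.
\end{align*}
Coordinate $i$ is \emph{active} at time $s$ if $e_i(s)=1$. For $\alpha\in\cM_*$, we consider the solution $\Phi=\Phi_{t,\alpha}$ on $[s_0,1]\times\R^D$ of
\begin{align}\label{e.stagPDE}
\partial_s\Phi+\frac12\sum_{i=1}^De_i(s)\big(\partial_i^2\Phi+\alpha(s)(\partial_i\Phi)^2\big)=0,\qquad\Phi(1,\cdot)=\phi,
\end{align}
and the functionals
\begin{align*}
\sG(t,\alpha)=\Phi_{t,\alpha}(s_0,0)-\frac{\beta^2}2\sum_{i=1}^D\int_{t_i}^1(s-t_i-h^2)\alpha(s)\d s,\qquad \sG_*(t)=\min_{\alpha\in\cM_*}\sG(t,\alpha).
\end{align*}

We first explain the meaning of~\eqref{e.stagPDE}. Let $\alpha$ be a step function. On an interval $[a,b)$ where $\alpha=m$ and $e=(e_i)_{i\leq D}$ is constant, the Cole--Hopf transformation gives
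\begin{align}\label{e.CH}
\Phi(s,x)=\frac1m\log\E\exp\Big(m\Phi\big(b,x+\sqrt{b-s}\,\diag(e)\eta\big)\Big),
\end{align}
read as a plain expectation when $m=0$. Put $\pi_s(u)=\Lambda(\max\{s,\alpha^{-1}(u)\})-\Lambda(s)$. The standard cascade representation of this recursion~\cite[Theorem~2.9]{pan} is
\begin{align}\label{e.casc}
\Phi(s,x)=\E\log\iint e^{\beta(x+z^{\pi_s}(\omega))\cdot\tau+\frac{\beta^2}2(\Lambda(1)-\Lambda(s)-\pi_s(1))\cdot\tau\tau^\intercal}\d P_1(\tau)\d\fR(\omega).
\end{align}
Thus $\Phi(s,\cdot)$ is convex and even in each coordinate. Its derivatives of order $n\geq1$ are averaged cumulants of the bounded vector $\beta\tau$, so they are bounded by constants $C_n$ independent of $(s,t,\alpha)$. By~\eqref{e.stagPDE}, $\Phi-\phi$ is also uniformly bounded.

Let $(\bar t,\bar\alpha)$ be a second such pair, with solution $\bar\Phi$ and indicators $\bar e_i$. Write $d=|t-\bar t|+\|\alpha-\bar\alpha\|_{L^1}$. The difference $V=\bar\Phi-\Phi$ solves a linear parabolic equation with zero terminal value, drift $\frac12e_i\alpha\,\partial_i(\Phi+\bar\Phi)$, and a source bounded by $C(|\alpha-\bar\alpha|+\sum_i|e_i-\bar e_i|)$. The Feynman--Kac formula, followed by interpolation between derivatives of orders $0$ and $3n$, gives
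\begin{align}\label{e.cont}
\|V\|_\infty\leq Cd,\qquad\|\nabla^nV\|_\infty\leq C'_nd^{2/3},\quad\forall n\geq1.
\end{align}

We define $\Phi_{t,\alpha}$ for general $\alpha\in\cM_*$ by continuity. The bounds, the convexity, and the evenness persist. Equation~\eqref{e.stagPDE} and its spatial derivatives hold after integration in time, which suffices for It\^o's formula. The functional $\sG$ is continuous, so the minimum defining $\sG_*$ is attained and $\sG_*$ is continuous.

For $\alpha\in\cM$, the function $\Phi_\alpha$ in~\eqref{e.PDE} is by definition the restriction of $\Phi_{t^\circ,\alpha}$ to times in $[0,1]$. We have
\begin{align}\label{e.GFP}
\sG(t^\circ,\alpha)=\sF(\alpha)=\sP(\alpha^{-1}),\qquad\forall\alpha\in\cM.
\end{align}
The first identity holds since $\alpha=0$ on $[-h^2,0)$. For step functions, the second follows from~\eqref{e.casc}, from $\Lambda(1)\cdot\tau\tau^\intercal=D(1+h^2)$, and from $2\int_0^1s\alpha(s)\d s=1-\int_0^1(\alpha^{-1})^2$. It extends to $\cM$ by continuity.

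The next bound is Guerra's~\cite{guerra}, as adapted to vector spins in~\cite{panVec}. We give the proof because, for $h>0$, our trial overlaps $\Lambda(s)-h^2\Id$ need not be positive semi-definite.

\begin{proposition}\label{p.guerra}
For $Q\in\cS$, $\delta>0$, and $N\in\N$,
\begin{align*}
\frac1N\E\log\int_{\{|\sigma\sigma^\intercal/N-Q|\leq\delta\}}e^{\beta H_N(\sigma)}\d P_N(\sigma)\leq\sG_*(t(Q))+\frac{\beta^2\delta^2}4 .
\end{align*}
\end{proposition}

\begin{proof}
We may assume that the domain of integration has positive measure. By rotation invariance, we may also assume that $Q=\diag(\lambda_i)$. With $t=t(Q)$, we then have $\Lambda(1)=Q+h^2\Id$. Take a step function $\alpha\in\cM_*$ and let $\pi=\Lambda\circ\alpha^{-1}$. For $r\in[0,1]$, consider the Hamiltonian
\begin{align*}
\beta\sqrt r\,H_N(\sigma)+\beta\sqrt{1-r}\,Z^\pi_N(\omega)\cdot\sigma+(1-r)\frac{\beta^2}2(\Lambda(1)-\pi(1))\cdot\sigma\sigma^\intercal
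\end{align*}
with reference measure $\one_{\{|\sigma\sigma^\intercal/N-Q|\leq\delta\}}\d P_N\d\fR$. Let $G(r)$ be $N^{-1}$ times its expected log-partition function, and let $\la\cdot\ra_r$ be its Gibbs measure.

The quantity to be bounded is $G(1)$. At $r=0$, we drop the constraint. The cascade recursion then factorizes over the sites, and~\eqref{e.casc} yields $G(0)\leq\Phi_{t,\alpha}(s_0,0)$. With $R=\sigma\sigma^\intercal/N$ and $R'=\sigma\sigma'^\intercal/N$, Gaussian integration by parts gives
\begin{align*}
G'(r)=\frac{\beta^2}2\E\la\xi(R)-\Lambda(1)\cdot R\ra_r-\frac{\beta^2}2\E\la\xi(R')-\pi(\omega\wedge\omega')\cdot R'\ra_r .
\end{align*}
Note that $2(\xi(a)-c\cdot a)=|a-c+h^2\Id|^2-|c-h^2\Id|^2$ for all matrices $a,c$. Using the invariance of the cascade conditionally on $H_N$, we obtain
\begin{align*}
G'(r)&\leq\frac{\beta^2}4\Big(\delta^2-|\Lambda(1)-h^2\Id|^2+\int|\Lambda(s)-h^2\Id|^2\d\mu(s)\Big)\\
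&=\frac{\beta^2\delta^2}4-\frac{\beta^2}2\sum_i\int_{t_i}^1(s-t_i-h^2)\alpha(s)\d s .
\end{align*}
Hence $G(1)\leq\sG(t,\alpha)+\beta^2\delta^2/4$. Step functions are dense in $\cM_*$, so the result follows.
\end{proof}

We next compute the first variation of $\sG$. Given $(t,\alpha)$ and a Brownian motion $B$ in $\R^D$, let $X$ solve
\begin{align*}
\d X_{i,s}=e_i(s)\big(\alpha(s)\partial_i\Phi(s,X_s)\d s+\d B_{i,s}\big),\qquad X_{s_0}=0 .
\end{align*}
For $s\leq t_i$, we have $X_{i,s}=0$ and therefore $\partial_i\Phi(s,X_s)=0$ by evenness. Define
\begin{align*}
\chi_i=\E\,\partial_i^2\Phi(t_i,X_{t_i}),\qquad
\Gamma(s)=\sum_{i=1}^De_i(s)\Big(\E\big(\partial_i\Phi(s,X_s)\big)^2-\beta^2(s-t_i-h^2)\Big).
\end{align*}
The function $\Gamma$ is right-continuous. Its $i$-th term jumps by $\beta^2h^2\geq0$ at $t_i$, and there are no other jumps. It\^o's formula gives $\d\,\partial_i\Phi(s,X_s)=\sum_je_j\,\partial_i\partial_j\Phi\,\d B_{j,s}$, so the right derivative of $\Gamma$ is
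\begin{align}\label{e.Gamma'}
\Gamma'(s)=\sum_{i,j}e_i(s)e_j(s)\,\E\big(\partial_i\partial_j\Phi(s,X_s)\big)^2-\beta^2\sum_ie_i(s).
\end{align}
On an interval where exactly the first $k$ coordinates are active, set $L=\frac1k\sum_{i\leq k}\partial_i^2\Phi$. Differentiating~\eqref{e.stagPDE} twice and using It\^o's formula, we get for almost every $s$ in that interval
\begin{align}\label{e.L'}
\frac{\d}{\d s}\E L(s,X_s)=-\frac{\alpha(s)}k\sum_{i,j\leq k}\E\big(\partial_i\partial_j\Phi(s,X_s)\big)^2=-\alpha(s)\Big(\beta^2+\frac{\Gamma'(s)}k\Big).
\end{align}

\begin{lemma}\label{l.var}
For $t\in\cT$ and $\alpha,\tilde\alpha\in\cM_*$, we have
\begin{gather}
\frac{\d}{\d\eps}\sG\big(t,\alpha+\eps(\tilde\alpha-\alpha)\big)\Big|_{\eps=0+}=\frac12\int_{s_0}^1(\tilde\alpha-\alpha)\Gamma\,\d s,\label{e.var_alpha}\\
\Phi_{\bar t,\alpha}(s_0,0)-\Phi_{t,\alpha}(s_0,0)=-\frac12\sum_i(\bar t_i-t_i)\chi_i+o(|\bar t-t|)\quad\text{as }\bar t\to t.\label{e.var_t}
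\end{gather}
\end{lemma}

\begin{proof}
In the notation of~\eqref{e.cont}, It\^o's formula for $V(s,X_s)$ gives
\begin{align*}
V(s_0,0)=\frac12\sum_i\E\int_{s_0}^1\Big[(\bar e_i-e_i)\partial_i^2\bar\Phi+(\bar e_i\bar\alpha-e_i\alpha)(\partial_i\bar\Phi)^2+e_i\alpha(\partial_iV)^2\Big](s,X_s)\,\d s.
\end{align*}
By~\eqref{e.cont}, dropping the last term and replacing $\bar\Phi$ by $\Phi$ costs $O(d^{4/3})$. Taking $\bar t=t$ and $\bar\alpha=\alpha+\eps(\tilde\alpha-\alpha)$ yields~\eqref{e.var_alpha}. Taking $\bar\alpha=\alpha$ yields~\eqref{e.var_t}, because $\E\partial_i^2\Phi(s,X_s)\to\chi_i$ and $\E(\partial_i\Phi(s,X_s))^2\to0$ as $s\to t_i$.
\end{proof}

\begin{lemma}\label{l.opt}
Let $\alpha$ minimize $\sG(t,\cdot)$ over $\cM_*$. For every $s\in\supp\mu\cap(s_0,1)$,
\begin{align*}
\Gamma(s-)=\Gamma(s)=0\qquad\text{and}\qquad\Gamma'(s)\leq0 .
\end{align*}
\end{lemma}

\begin{proof}
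Let $K(s)=\int_s^1\Gamma$. By~\eqref{e.var_alpha} and Fubini's theorem, $\int K\d\tilde\mu\geq\int K\d\mu$ for every probability measure $\tilde\mu$ on $[s_0,1]$. So every point $s$ of $\supp\mu$ minimizes $K$. The one-sided derivatives of $K$ then give $\Gamma(s)\leq0\leq\Gamma(s-)$. Since $\Gamma$ has no downward jumps, both values vanish. Finally, $0\leq K(s+\eps)-K(s)=-\frac12\Gamma'(s)\eps^2+o(\eps^2)$ as $\eps\downarrow0$.
\end{proof}

\section{Consequences of the rotational symmetry}

The goal of this section is to show that $t^\circ$ is the only maximizer of $\sG_*$. We identify $\R^k$ with the span of the first $k$ coordinates of $\R^D$. Let $\cC_k$ be the class of smooth $u:\R^k\to\R$, with bounded derivatives of every positive order, such that
\begin{align*}
\nabla u(x)=w_u(|x|)\,x\quad\text{for a nonnegative decreasing continuous function }w_u .
\end{align*}
The displayed condition says that $u$ is an increasing concave function of $|x|^2$. For $j<k$, the restriction of $u\in\cC_k$ to $\R^j$ lies in $\cC_j$ and has the same $w_u$.

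The first lemma rests on the classical concavity of ratios of modified Bessel functions.

\begin{lemma}\label{l.phi}
We have $\phi\in\cC_D$, and $|\nabla^2\phi(x)|^2$ is a decreasing function of $|x|$.
\end{lemma}

\begin{proof}
Let $y(r)$ be the radial derivative of $\phi$. We have $y(0)=0$ and $y,y'\geq0$ on $[0,\infty)$, and~\eqref{e.phi} reads $y'+y^2+(D-1)y/r=D\beta^2$. One differentiation gives $(D-1)(y/r)'=-y''-2yy'$. Differentiating again and using $(y/r)''=(y''-2(y/r)')/r$, we find
\begin{align*}
y'''+\Big(2y+\frac{D+1}r\Big)y''=-2(y')^2-\frac{4yy'}r\leq0 .
\end{align*}
So $r^{D+1}e^{2\phi}y''$ is decreasing and vanishes at $0$, which shows that $y$ is concave. Hence $y'$ and $w_\phi=y/r$ are decreasing, and so is $|\nabla^2\phi|^2=(y')^2+(D-1)(y/r)^2$.
\end{proof}

\begin{lemma}\label{l.step}
Let $u\in\cC_k$, $m\geq0$, and $\delta>0$. Set $\tilde u(x)=\frac1m\log\E e^{mu(x+\sqrt\delta\eta)}$, read as $\E u(x+\sqrt\delta\eta)$ if $m=0$. Let $Y_x\in\R^k$ have density proportional to $\exp(mu(y)-|y-x|^2/(2\delta))$. Then:
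\begin{enumerate}
\item\label{i.mono} the law of $|Y_x|$ is a stochastically increasing function of $|x|$;
\item\label{i.class} $\tilde u\in\cC_k$;
\item\label{i.ward} $\displaystyle\E\, w_u(|Y_x|)\geq\frac{w_{\tilde u}(|x|)}{1+m\delta\, w_{\tilde u}(|x|)}$ for every $x\in\R^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a nonzero entire series with nonnegative coefficients. Then $v\mapsto\log S(e^v)$ is convex. Consequently, $zS'(z)/S(z)$ is increasing in $z>0$, and $S(r'\rho)/S(r\rho)$ is increasing in $\rho>0$ whenever $r'>r>0$. For any weight $n$, the probability densities proportional to $n(\rho)S(r\rho/\delta)$ are therefore stochastically increasing in $r$.

Let $A(z)$ be the average of $e^{z\theta_1}$ over unit vectors $\theta\in\R^k$. Both $A(z)$ and $A_1(z)=zA'(z)$ are series of the above kind. By continuity, it suffices to consider $r=|x|>0$. The density of $\rho=|Y_x|$ is proportional to $n(\rho)A(r\rho/\delta)$ for a weight $n$ independent of $r$. This proves~\eqref{i.mono}.

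The function $\tilde u$ is radial with bounded derivatives, so $\nabla\tilde u(x)=\tilde w(r)x$ for some continuous $\tilde w$. Differentiation under the integral and integration by parts give, respectively,
\begin{align*}
\nabla\tilde u(x)=\E[w_u(\rho)Y_x],\qquad\E Y_x=x+m\delta\nabla\tilde u(x).
\end{align*}
Also, $\E[x\cdot Y_x\,|\,\rho]=\delta g(\rho)$, where $g(\rho)=(A_1/A)(r\rho/\delta)$ is positive and increasing. Taking inner products with $x$, we get $r^2\tilde w=\delta\E[w_u(\rho)g(\rho)]\geq0$ and $r^2(1+m\delta\tilde w)=\delta\E g(\rho)$. Therefore,
\begin{align*}
\frac{\tilde w(r)}{1+m\delta\tilde w(r)}=\frac{\E[w_u(\rho)g(\rho)]}{\E g(\rho)}=\frac{\int w_u(\rho)n(\rho)A_1(r\rho/\delta)\d\rho}{\int n(\rho)A_1(r\rho/\delta)\d\rho}.
\end{align*}
Since $w_u$ is decreasing, the last expression is decreasing in $r$. Hence so is $\tilde w$, which proves~\eqref{i.class}. By Chebyshev's association inequality, the middle expression is at most $\E w_u(\rho)$, which proves~\eqref{i.ward}.
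\end{proof}

\begin{lemma}\label{l.radial}
Let $t\in\cT$ satisfy $t_1\leq\dots\leq t_D$, and let $\alpha\in\cM_*$. If $s\in[t_j,1]$, then the restriction of $\Phi_{t,\alpha}(s,\cdot)$ to $\R^j$ belongs to $\cC_j$.
\end{lemma}

\begin{proof}
By~\eqref{e.cont}, we may assume that $\alpha$ is a step function. We argue backward in time, starting from Lemma~\ref{l.phi}. On an interval where exactly the first $k$ coordinates are active and $\alpha$ is constant, the restriction of~\eqref{e.CH} to $\R^k$ is the map $u\mapsto\tilde u$ of Lemma~\ref{l.step}. This map preserves $\cC_k$. When some coordinates cease to be active, we restrict to the remaining ones.
\end{proof}

We come to the main estimate. It compares $\chi_i$ for the two earliest groups of coordinates.

\begin{proposition}\label{p.key}
Let $t\in\cT$ satisfy $t_1=\dots=t_k<t_{k+1}\leq\dots\leq t_D$, and assume that $b=t_{k+1}<1$. Let $\alpha$ be a minimizer of $\sG(t,\cdot)$ that vanishes on $[s_0,t_1)$. Then
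\begin{align*}
\chi_i-\chi_j<\beta^2\int_{t_1}^b\alpha(s)\d s\qquad\text{whenever }t_i=t_1\text{ and }t_j=b .
\end{align*}
\end{proposition}

\begin{proof}
For $s\in[t_1,b]$, we have $X_s\in\R^k$, and the restriction of $\Phi(s,\cdot)$ to $\R^k$ is in $\cC_k$ by Lemma~\ref{l.radial}. Write its gradient as $w_s(|x|)x$. Recall that $L=\frac1k\sum_{i\leq k}\partial_i^2\Phi$. Since $\Phi$ is convex and $w_s$ is decreasing,
\begin{align}\label{e.L<w}
0\leq L(s,x)=w_s(|x|)+\frac{|x|}kw_s'(|x|)\leq w_s(|x|),\qquad x\in\R^k.
\end{align}
By Lemma~\ref{l.radial}, $\Phi(b,\cdot)$ is also radial on $\R^j$, and the $j$-th coordinate of $X_b$ is zero. Together with $X_{t_1}=0$, this gives
\begin{align*}
\chi_i=L(t_1,0),\qquad\chi_j=\E\, w_b(|X_b|).
\end{align*}

Let $a$ be the largest point of $\supp\mu\cap[t_1,b]$. If this set is empty, let $a=b$. By Fubini's theorem and Lemma~\ref{l.opt}, in both cases
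\begin{align}\label{e.Fubini}
\int_{t_1}^a\alpha(s)\Gamma'(s)\d s=\int_{[t_1,a)}\big(\Gamma(a-)-\Gamma(s)\big)\d\mu(s)=0 .
\end{align}
Integrating~\eqref{e.L'}, we get $\chi_i=\E L(a,X_a)+\beta^2\int_{t_1}^a\alpha$. It remains to prove that
\begin{align}\label{e.goal}
\E\, w_b(|X_b|)>\E L(a,X_a)-\beta^2\int_a^b\alpha(s)\d s .
\end{align}

\emph{Case $a=b$.} The function $rw_b(r)$ is bounded. It is not identically zero, because $\Phi(b,\cdot)-\phi$ is bounded and $\phi$ is not. So $w_b$ is not constant, and the last inequality in~\eqref{e.L<w} at $s=b$ is strict on a nonempty open set. By Girsanov's theorem, the law of $X_b$ is equivalent to the Lebesgue measure on $\R^k$. This gives~\eqref{e.goal}.

\emph{Case $a<b$.} Now $a\in\supp\mu$, and $\alpha$ equals a constant $m>0$ on $[a,b]$. Put $\delta=b-a$ and $\ell=L(a,X_a)$. By Girsanov's theorem and~\eqref{e.stagPDE}, the law of $X_b$ given $X_a=x$ is that of $Y_x$ in Lemma~\ref{l.step}, with $u=\Phi(b,\cdot)|_{\R^k}$ and $\tilde u=\Phi(a,\cdot)|_{\R^k}$. Part~\eqref{i.ward} of that lemma and~\eqref{e.L<w} yield
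\begin{align*}
\E\, w_b(|X_b|)\geq\E\frac{w_a(|X_a|)}{1+m\delta w_a(|X_a|)}\geq\E\frac{\ell}{1+m\delta\ell}=\E\ell-m\delta\,\E\frac{\ell^2}{1+m\delta\ell}.
\end{align*}
Lemma~\ref{l.opt} gives $\Gamma'(a)\leq0$. By the Cauchy--Schwarz inequality and~\eqref{e.Gamma'},
\begin{align}\label{e.stab}
\E\ell^2\leq\frac1k\sum_{i',j'\leq k}\E\big(\partial_{i'}\partial_{j'}\Phi(a,X_a)\big)^2\leq\beta^2 .
\end{align}
Since $\ell^2/(1+m\delta\ell)<\ell^2$ whenever $\ell>0$, it follows that $\E[\ell^2/(1+m\delta\ell)]<\beta^2$. As $m\delta=\int_a^b\alpha$, we obtain~\eqref{e.goal}.
\end{proof}

\begin{proposition}\label{p.max}
For every $t\in\cT\setminus\{t^\circ\}$, we have $\sG_*(t)<\sG_*(t^\circ)$.
\end{proposition}

\begin{proof}
Since $\sG_*$ is symmetric, we may order the entries of $t$ increasingly. Let $k$ and $l$ be the multiplicities of its two smallest values. Let $\hat t\in\cT$ be obtained by replacing these $k+l$ entries with their average. Then $\hat t$ has fewer distinct values than $t$, so by induction it suffices to show that $\sG_*(t)<\sG_*(\hat t)$.

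Let $v\in\R^D$ have its first $k$ entries equal to $-1/k$, its next $l$ entries equal to $1/l$, and the rest zero. Then $t=\hat t+r_1v$ for some $r_1>0$. Fix $r\in(0,r_1)$ and let $t^r=\hat t+rv$. Denote the two smallest values of $t^r$ by $c<b$, and note that $b<1$. Choose a minimizer $\alpha$ of $\sG(t^r,\cdot)$. This functional does not depend on the values of $\alpha$ on $[s_0,c)$, so we may take them to be zero.

The one-sided derivatives of $y\mapsto\int_y^1(s-y-h^2)\alpha(s)\d s$ are $h^2\alpha(y\pm)-\int_y^1\alpha$. Combining this with~\eqref{e.var_t} and $\alpha(c-)=0$, we get
\begin{align*}
\frac{\d}{\d\eps}\sG(t^r+\eps v,\alpha)\Big|_{\eps=0+}=\frac12\Big(\frac1k\sum_{i\leq k}\chi_i-\frac1l\sum_{k<j\leq k+l}\chi_j-\beta^2\int_c^b\alpha-\beta^2h^2\alpha(b)\Big).
\end{align*}
This is negative by Proposition~\ref{p.key}. We have $\sG_*(t^r+\eps v)\leq\sG(t^r+\eps v,\alpha)$, with equality at $\eps=0$. So the continuous function $r\mapsto\sG_*(t^r)$ has a negative upper right Dini derivative at every point of $(0,r_1)$. It is therefore strictly decreasing on $[0,r_1]$.
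\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorems~\ref{t.iso} and~\ref{t.formula}]
For a nonempty compact set $K\subset\cS$, let $Z(K)$ be the integral of $e^{\beta H_N}\d P_N$ over $\{\sigma\sigma^\intercal/N\in K\}$. Cover $K$ by finitely many small balls centered in $K$. Apply Proposition~\ref{p.guerra} and Gaussian concentration~\cite[Theorem~1.2]{pan} to each ball. For every $\kappa>0$, this gives $C<\infty$ such that
\begin{align}\label{e.cover}
\mathbb P\Big(\frac1N\log Z(K)\geq\max_{Q\in K}\sG_*(t(Q))+\kappa\Big)\leq Ce^{-N/C}.
\end{align}
Likewise, $\frac1N\log Z(\cS)$ is within $\kappa$ of $F_N$ outside an event of exponentially small probability. Taking $K=\cS$ and using Proposition~\ref{p.max}, then~\eqref{e.GFP} and Proposition~\ref{p.lower}, we get
\begin{align}\label{e.chain}
\limsup_{N\to\infty}F_N\leq\sG_*(t^\circ)\leq\min_{\cM}\sF=\inf_\zeta\sP(\zeta)\leq\liminf_{N\to\infty}F_N .
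\end{align}
The minimum exists by compactness. This proves the formula in Theorem~\ref{t.formula}.

Next, let $K=\{Q\in\cS:|Q-\Id|\geq\eps\}$, which we may assume is nonempty. By Proposition~\ref{p.max} and~\eqref{e.chain}, the maximum in~\eqref{e.cover} equals $\lim_NF_N-4\kappa$ for some $\kappa>0$. Hence $Z(K)/Z(\cS)\leq e^{-\kappa N}$ outside an event of exponentially small probability. This proves Theorem~\ref{t.iso}.

It remains to prove strict convexity. Let $\alpha_0\neq\alpha_1$ be in $\cM$, let $\theta\in(0,1)$, and set $\alpha_\theta=(1-\theta)\alpha_0+\theta\alpha_1$. Let $\Phi$ and $X$ correspond to $(t^\circ,\alpha_\theta)$, so that $X_0$ has the law of $h\eta$. Put $u_s=\nabla\Phi(s,X_s)$. For $j\in\{0,\theta,1\}$, let $Y^j_s=X_0+B_s-B_0+\int_0^s\alpha_j(r)u_r\d r$. It\^o's formula gives
\begin{align*}
\E\Phi_{\alpha_j}(0,X_0)=\E\phi(Y^j_1)-\frac12\int_0^1\alpha_j\E|u_s|^2\d s+\frac12\int_0^1\alpha_j\E\big|u_s-\nabla\Phi_{\alpha_j}(s,Y_s^j)\big|^2\d s .
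\end{align*}
The last term is nonnegative, and it vanishes for $j=\theta$ since $Y^\theta=X$. Also, $Y^\theta_1=(1-\theta)Y_1^0+\theta Y_1^1$. As $\phi$ is strictly convex, it suffices to show that $\E|Y_1^1-Y_1^0|^2>0$.

With $J(s)=\int_s^1(\alpha_1-\alpha_0)$, we have
\begin{align*}
Y_1^1-Y_1^0=J(0)u_0+\int_0^1J(s)\nabla^2\Phi(s,X_s)\d B_s .
\end{align*}
The second moment is at least $\int_0^1J(s)^2\,\E|\nabla^2\Phi(s,X_s)|^2\d s$. This is positive, because $J$ is not identically zero, $\Phi(s,\cdot)$ is not affine, and $X_s$ has full support for $s>0$.
\end{proof}

From now on $t=t^\circ$, so that on $[0,1]$
\begin{align*}
\Gamma(s)=\E|\nabla\Phi(s,X_s)|^2-D\beta^2s,\qquad\Gamma'(s)=\E|\nabla^2\Phi(s,X_s)|^2-D\beta^2 .
\end{align*}
By~\eqref{e.chain}, the minimizer of $\sF$ also minimizes $\sG(t^\circ,\cdot)$ over $\cM_*$. By~\eqref{e.phi}, we have $\Gamma(1)<0$. So $1$ does not minimize the function $s\mapsto\int_s^1\Gamma$ from the proof of Lemma~\ref{l.opt}, and it is not in the support of the Parisi measure. Hence Lemma~\ref{l.opt} applies at every point of this support.

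\begin{proof}[Proof of Theorem~\ref{t.AT}]
Let $\alpha=\one_{[q,1]}$. Then $X_q$ has the law of $\sqrt{q+h^2}\,\eta$, and~\eqref{e.phi} gives $\Phi(s,\cdot)=\phi+D\beta^2(1-s)/2$ for $s\geq q$. So~\eqref{e.AT} states that $\Gamma(q)=0$ and $\Gamma'(q)\leq0$. These conditions are necessary by Lemma~\ref{l.opt}.

Conversely, assume~\eqref{e.AT}. We claim that $\Gamma'(s)\leq\Gamma'(q)$ for all $s\in[0,1]$. On $[0,q]$, this holds because $\nabla^2\Phi(s,X_s)$ is a martingale there. For $s\geq q$, let $U=|\nabla^2\phi|^2$ and $v(r,x)=\E[U(X_{q+r})\,|\,X_q=x]$. By Lemma~\ref{l.phi} and Lemma~\ref{l.step}\,\eqref{i.mono} with $u=\phi$ and $m=1$, the function $v(r,\cdot)$ is radial and decreasing. It has bounded derivatives and solves $\partial_rv=\frac12\Delta v+\nabla\phi\cdot\nabla v$. If $q+h^2>0$, Gaussian integration by parts gives
\begin{align*}
\frac{\d}{\d r}\E U(X_{q+r})=\E\Big[\Big(\frac1{2(q+h^2)}+w_\phi(|X_q|)\Big)X_q\cdot\nabla v(r,X_q)\Big]\leq0 .
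\end{align*}
If $q+h^2=0$, then $X_q=0$ and we simply use $U\leq U(0)$. The claim follows.

Thus $\Gamma$ is decreasing on $[0,1]$ and vanishes at $q$. Hence $(\tilde\alpha-\alpha)\Gamma\geq0$ for every $\tilde\alpha\in\cM$. By~\eqref{e.var_alpha} and convexity, $\alpha$ minimizes $\sF$.

Now let $h=0$. Since $\nabla^2\phi(0)=\beta^2\Id$, condition~\eqref{e.AT} holds at $q=0$ exactly when $\beta\leq1$. Also, $\sF(\one_{[0,1]})=D\beta^2/4$. Suppose that~\eqref{e.AT} held at some $q>0$. Then $\Gamma$ would be decreasing with $\Gamma(0)=\Gamma(q)=0$, so $\Gamma'=0$ on $[0,q]$. The martingale $\nabla^2\Phi(s,X_s)$ would have a constant second moment there and a deterministic initial value. Hence $\nabla^2\phi$ would be constant, which is impossible for a strictly convex Lipschitz function. The remaining assertions now follow from the uniqueness of the minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.GS}]
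We first show that the minimizer $\alpha$ of $\sF$ satisfies
\begin{align}\label{e.mass}
\beta\int_0^1\alpha(s)\d s\leq1 .
\end{align}
Let $a_0\leq a_1$ be the extreme points of $\supp\mu$, and let $L=\Delta\Phi/D$. On $[a_1,1]$, the function $\Phi(s,\cdot)$ differs from $\phi$ by a constant. So~\eqref{e.phi} and $\Gamma(a_1)=0$ give $\E L(a_1,X_{a_1})=\beta^2(1-a_1)$. As in~\eqref{e.Fubini}, we have $\int_{a_0}^{a_1}\alpha\Gamma'=0$, and~\eqref{e.L'} yields $\E L(a_0,X_{a_0})=\beta^2\int_0^1\alpha$. The left side is at most $\beta$, as in~\eqref{e.stab}. This proves~\eqref{e.mass}.

Write $E_N=\frac1N\E\max H_N$. For $\eps\in(0,1)$, let $e^{-C_\eps}$ be the $P_1$-measure of a ball of radius $\eps$ centered on the sphere. On configurations, $H_N$ is Lipschitz with constant $\sqrt{2D}\,\|(g_{ij})\|_{\mathrm{op}}+h(\sum_i|g_i|^2)^{1/2}$. The mean of this constant is at most $C\sqrt N$, with $C$ depending only on $D$ and $h$. Restricting each spin to lie within $\eps$ of its value in a ground state, we obtain
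\begin{align}\label{e.EF}
F_N/\beta\leq E_N\leq F_N/\beta+C\eps+C_\eps/\beta .
\end{align}
Similarly,
\begin{align}\label{e.phi_bd}
(1-\eps)\sqrt D|x|-C_\eps/\beta\leq\phi(x)/\beta\leq\sqrt D|x| .
\end{align}

The function $\Phi_\alpha/\beta$ solves~\eqref{e.PDE} with coefficient $\beta\alpha$ and terminal value $\phi/\beta$. The recursion~\eqref{e.CH} is monotone in the terminal value. Given $\gamma$ and $\beta\geq\sup\gamma$, take $\alpha=\gamma/\beta$ on $[0,1)$. Then~\eqref{e.phi_bd} gives $\sF(\alpha)/\beta\leq\sE(\gamma)$. By Theorem~\ref{t.formula} and~\eqref{e.EF}, letting $\beta\to\infty$ and then $\eps\to0$ yields $\limsup_NE_N\leq\inf\sE$. In particular, $\inf\sE$ is finite.

For the converse, use~\eqref{e.mass} to choose a step function $\alpha\in\cM$ with $\sF(\alpha)\leq\min\sF+1$ and $\beta\int_0^1\alpha\leq2$. Let $\gamma=(1-\eps)\beta\alpha$. The solution with coefficient $\beta\alpha$ and terminal value $(1-\eps)\sqrt D|x|$ is $(1-\eps)\Psi_\gamma$. By~\eqref{e.phi_bd},
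\begin{align*}
\frac{\sF(\alpha)}\beta\geq(1-\eps)\E\Psi_\gamma(0,h\eta)-\frac D2\int_0^1s\,\beta\alpha(s)\d s-\frac{C_\eps}\beta\geq(1-\eps)\sE(\gamma)-2D\eps-\frac{C_\eps}\beta .
\end{align*}
Hence $\liminf_NE_N\geq(1-\eps)\inf\sE-2D\eps-(C_\eps+1)/\beta$. We let $\beta\to\infty$ and then $\eps\to0$.
\end{proof}

\end{document}
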